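\documentclass[11pt]{amsart}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[centering,margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}
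\newcommand{\CP}{\mathcal P}\newcommand{\CT}{\mathcal T}\newcommand{\CU}{\mathcal U}
\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\hD}{\widehat{\mathcal D}}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}\newcommand{\si}{\sigma}\newcommand{\vt}{\vartheta}

\begin{document}

\title{Q-Systems, Weyl Group Symmetry, and the Affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which $Q$-systems attached to symmetrizable Cartan matrices are discrete integrable. If the Cartan matrix is of finite or affine type, we prove uniformly that the classical and quantum systems are integrable, and we describe their rings of conserved quantities. This includes the $Q$-systems of types $F_4^{(1)}$ and $G_2^{(1)}$. If it is of indefinite type, we show there are no nonconstant rational first integrals on any invariant symplectic leaf. Both results come from a Weyl group symmetry of the asymptotic form of the dynamics. The same symmetry identifies the equivariant $K$-theory of the affine Grassmannian of any adjoint simple group with the quantum upper cluster algebra of its $Q$-system.
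\end{abstract}

\maketitle

\section{Introduction}

The characters of Kirillov--Reshetikhin modules satisfy recurrences called $Q$-systems, one for each affine Dynkin diagram \cite{HKOTT}. Apart from type $A_{2r}^{(2)}$, these recurrences are sequences of cluster mutations \cite{Ked,DK09,Wil}, so they define symplectic birational maps and have natural quantizations. Our purpose is to settle the integrability of these maps for all symmetrizable Cartan matrices, and to identify the algebras on which they act in finite type.

Williams \cite{Wil}, extending the type $A$ results of \cite{GSV}, proved Liouville integrability in the simply-laced and twisted types other than $A_{2r}^{(2)}$ by comparison with factorization mappings on double Bruhat cells. He also proved that the factorization mappings of affine Kac--Moody groups are integrable. The nonsimply-laced untwisted systems, whose nodes evolve at different speeds, are not of this form. Conserved quantities in type $B_r^{(1)}$ were found in \cite{Vic}, and Di Francesco and Kedem \cite{DK24} used Koornwinder--Macdonald theory to prove quantum integrability in every nonexceptional type. These results leave out $F_4^{(1)}$ and $G_2^{(1)}$.

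We attach a $Q$-system to any indecomposable symmetrizable Cartan matrix $C$ together with a compatible list $t$ of speeds. The systems just discussed, other than $A_{2r}^{(2)}$, have $C$ of finite type, and the factorization mappings are the case $t=1$. The phase space is a Poisson torus whose symplectic leaves are preserved by the dynamics and have dimension $2r$, where $r$ is the rank of $C$.

\begin{thm*}\emph{(\ref{thm:integrable}, \ref{thm:all})}
If $C$ is of finite or affine type, then on every symplectic leaf the $Q$-system has $r$ algebraically independent, Poisson-commuting conserved Laurent polynomials. If $C$ is of indefinite type, every conserved rational function on a symplectic leaf is constant.
\end{thm*}

Since $A_{2r}^{(2)}$ is treated in \cite{DK24}, it follows that the $Q$-system of every affine Dynkin diagram is Liouville integrable. It also follows that the integrability theorem of \cite{Wil} extends to no further Kac--Moody groups. A related boundary was found in \cite{GP} for the algebraic entropy of bipartite $T$-systems.

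The conserved quantities are constructed directly in the quantum torus, where we can describe all of them.

\begin{thm*}\emph{(\ref{thm:integrable}, \ref{thm:all})}
If $C$ is of finite or affine type, the elements of the quantum torus conserved by the quantum $Q$-system form a commutative polynomial ring in $r$ generators over the center of the quantum torus.
\end{thm*}

These generators are Hamiltonians of $q$-difference Toda type. For other constructions of such operators see \cite{Eti,DK24,Toda}; we do not use them. We write the evolution as a free motion interrupted by quantum dilogarithms, as is done type by type in \cite{DK24}. We then solve the dynamics at one node exactly and regard the other nodes as a perturbation. In the resulting coordinates the perturbation is visibly invariant under a simple reflection. These symmetries, one for each node, force certain formal conserved series to be Laurent polynomials. This last step is modeled on the Frenkel--Mukhin algorithm for $q$-characters \cite{FM}.

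In finite type the argument produces a basis of the entire upper cluster algebra, and hence a concrete realization of it.

\begin{thm*}\emph{(\ref{thm:grass})}
Let $G$ be an adjoint simple group with Lie algebra $\fg$ and universal cover $\widetilde G$. The quantum upper cluster algebra of the $Q$-system of type $\fg^{(1)}$ is isomorphic to the complexified convolution ring $K^{\widetilde G(\CO)\rtimes\BC^*}(\Gr_G)$. The conserved quantities correspond to the representation ring of $\widetilde G\times\BC^*$.
\end{thm*}

Cautis and Williams proved that the coherent Satake category of $GL_n$ is a monoidal categorification of a quantum cluster algebra, and conjectured the analogue in all types \cite[Conjecture 1.10]{CW}. Dumanski \cite{Dum} constructed the expected exchange relations in simply-laced types. The theorem gives the predicted ring isomorphism in all types, with the upper cluster algebra in place of the cluster algebra. We do not prove that these two algebras agree, or that cluster variables are classes of simple objects.

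\section{Q-Systems and Quantum Tori}

In this section we fix notation and express the $Q$-system as an automorphism of a completed quantum torus.

\subsection{Root Data}

\begin{defn}
\textbf{($Q$-systems)} Let $C$ be an indecomposable symmetrizable generalized Cartan matrix with index set $I$. Let $t=(t_a)_{a\in I}$ be positive integers such that all $C'_{ba}\coloneqq C_{ba}t_b/t_a$ are integers. The $Q$-system of $(C,t)$ is
\begin{equation}\label{eq:Q}
Q_{a,n+1}Q_{a,n-1}=Q_{a,n}^2-\prod_{b\ne a}\ \prod_{i=0}^{|C_{ba}|-1}Q_{b,\lfloor nt_b/t_a+i/|C_{ba}|\rfloor}.
\end{equation}
One unit of time takes $Q_{a,n}$ to $Q_{a,n+t_a}$.
\end{defn}

For $C$ of finite type and $t=1$ these are the systems of \cite{Wil}. The system of untwisted type $\fg^{(1)}$ arises when $C'$ is the Cartan matrix of $\fg$ and $C$ is its transpose, with $t_a=1$ for long roots of $\fg$ and $t_a=2$ or $3$ for short ones.

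Let $\Gamma=\bigoplus\BZ\ga_a$ be the root lattice of $C$, with positive cone $\Gamma_+$, Weyl group $W$, and a rational invariant form satisfying $(\ga_a,\ga_a)>0$. The coroots $\ga_a^\vee=2(\ga_a,-)/(\ga_a,\ga_a)$ satisfy $\ga_b^\vee(\ga_a)=C_{ba}$. We call elements of the radical $\Gamma_0$ of the form \emph{null}. Let $V=(\Gamma/\Gamma_0)\otimes\BQ$, of dimension $r$, and write $\bar\be$ for the image of $\be$ in $V$. Put
\[
\al_a=\bar\ga_a/t_a,\qquad \al_a^\vee=t_a\ga_a^\vee,\qquad P=\{\mu\in V:\al_a^\vee(\mu)\in\BZ\text{ for all }a\}.
\]
Thus $\al_b^\vee(\al_a)=C'_{ba}$ and $\al_a\in P$. In finite type let $\Lambda$ be the lattice with basis $\{\varpi_a\}$ dual to $\{\ga_a^\vee\}$, and otherwise let $\Lambda=\Gamma$. We write $\be'\le\be$ if $\be-\be'\in\Gamma_+$, and call $\be$ dominant if all $\ga_a^\vee(\be)\ge0$.

In finite and affine type we use the following standard facts \cite[Chapters 3, 4, 6]{Kac}. The form on $V$ is positive definite. In affine type $\Gamma_0=\BZ\delta$ with $\delta\in\Gamma_+$, the dominant elements of $\Lambda$ are the null ones, and there is a node $0$ such that the functional $\al_0^\vee$ is an integer combination of the other $\al_a^\vee$. Set $I_0=I\smallsetminus\{0\}$ in affine type and $I_0=I$ in finite type. Then $P$ is the weight lattice of the finite root system with simple roots $\{\al_a\}_{a\in I_0}$, and $W$ acts on $V$ through its Weyl group. We write $\omega_a$ for its fundamental weights and $\hgt$ for its height function. The stabilizer $W_\be$ of a dominant $\be\in\Lambda$ is generated by simple reflections.

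\subsection{Time Evolution}

Let $R=\BC[v^{\pm1}]$ and $q=v^N$, with $N$ divisible enough that all powers of $q$ below lie in $R$. Put $q_a=q^{(\ga_a,\al_a)/2}$. We write $x^\mu$ for the basis of the group ring $R[P]$ and $F$ for its fraction field.

\begin{defn}
\textbf{(Quantum Tori)} Let $\cD=\bigoplus_{\be\in\Lambda}Fz^\be$ be the ring of difference operators with $z^\be z^{\be'}=z^{\be+\be'}$ and $z^\be x^\mu=q^{(\be,\mu)}x^\mu z^\be$. The quantum torus $\CT\subset\cD$ is the $R$-span of the monomials
\[
e(\mu,\be)=q^{(\be,\mu)/2}x^\mu z^\be .
\]
The completion $\hD$ consists of the series $u=\sum u_\be z^\be$ whose support lies in a finite union of sets $\be-\Gamma_+$. Let $\fm$ be the set of series supported in $-\Gamma_+\smallsetminus\{0\}$, and $\CN$ the commutative ring of series supported in $\Gamma_0$.
\end{defn}

The group $W$ acts on $\cD$ by $e(\mu,\be)\mapsto e(w\mu,w\be)$. We call a series $s_a$-invariant if $u_{s_a\be}=s_a(u_\be)$ for all $\be$; such series form a subring. The free motion is the automorphism $\phi\colon e(\mu,\be)\mapsto e(\mu+\bar\be,\be)$. It commutes with $W$, and
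\[
\phi(fz^\be)=\chi_\be fz^\be,\qquad \chi_\be=q^{(\be,\be)/2}x^{\bar\be}.
\]
Note that $\chi_\be=1$ exactly when $\be$ is null.

Let $Y_{a,n}=e(-n\al_a,-\ga_a)$. Let $E_a(y)$ be the quantum dilogarithm, the power series with $E_a(0)=1$ and $E_a(y)=(1-q_a^{1/2}y)E_a(q_ay)$. Then
\begin{equation}\label{eq:kick}
\Ad(E_a(Y_{a,n}))\,e(\mu,\be)=\frac{E_a(Y_{a,n})}{E_a(q_a^mY_{a,n})}\,e(\mu,\be),\qquad m=\al_a^\vee(\mu)-n\ga_a^\vee(\be).
\end{equation}
The fraction is a series with coefficients in $R$, equal to $(1-Y_{a,n})^m$ at $v=1$.

\begin{defn}
\textbf{(Time Evolution)} Let $g$ be the product of the $E_a(Y_{a,n})$ for $a\in I$ and $1\le n\le t_a$, ordered from left to right by increasing time $n/t_a$. Factors with equal times commute. The time evolution is the automorphism $\si=\Ad(g)\circ\phi$ of $\hD$, and its fixed elements are called conserved.
\end{defn}

The classical phase space is the torus $\CX=\Spec\CT/(v-1)$, with Poisson bracket induced by $(q-1)^{-1}$ times the commutator. Its symplectic leaves are the level sets of the $z^\be$ with $\be$ null. By \eqref{eq:kick}, $\si$ specializes to a birational Poisson map of $\CX$ which restricts to a birational map of every leaf.

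\begin{prop}
Let $C$ be of finite type, and set $Q_{a,0}=e(0,\varpi_a)$ and $Q_{a,1}=e(\omega_a,\varpi_a)$. These extend to elements $Q_{a,n}$, $n\ge0$, with $\si(Q_{a,n})=Q_{a,n+t_a}$ and
\[
q^{(\varpi_a,\omega_a)}Q_{a,n+1}Q_{a,n-1}=Q_{a,n}^2-q_a^{1/2}M_{a,n},
\]
where $M_{a,n}$ is the Weyl-ordered form of the product in \eqref{eq:Q}.
\end{prop}

Up to normalization this is the quantum $Q$-system of \cite{DK24,Lin19,Lin24}.

\begin{proof}
Write $e_{a,n}=e(n\omega_a,\varpi_a)$, and let $g_{<s}$ be the ordered product of all $E_b(Y_{b,m})$ with $0<m/t_b<s$. Since $e_{a,n}$ commutes with $Y_{b,m}$ unless $b=a$ and $m\ne n$, the element $Q_{a,n}=\Ad(g_{<s})e_{a,n}$ is the same for all $s>0$ with $n-1<t_as\le n+1$. The identity $g_{<s+1}=g\phi(g_{<s})$ gives the first claim.

Now let $s=n/t_a$. By \eqref{eq:kick}, $Q_{a,n+1}=\Ad(g_{<s})\big((1-q_a^{1/2}Y_{a,n})e_{a,n+1}\big)$, while every other $Q_{b,m}$ in the relation equals $\Ad(g_{<s})e_{b,m}$. We have $q^{(\varpi_a,\omega_a)}e_{a,n+1}e_{a,n-1}=e_{a,n}^2$. Finally $Y_{a,n}e_{a,n}^2=e(s\nu,\nu)$ with $\nu=\sum_{b\neq a}|C_{ba}|\varpi_b$. This is the required product of the $e_{b,m}$, because $\sum_{i=0}^{k-1}\lfloor y+i/k\rfloor=\lfloor ky\rfloor$.
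\end{proof}

\begin{remark}\label{rem:fact}
In any type, interpolate $\log Q_{a,n}$ linearly between the times $n/t_a$. Then \eqref{eq:Q} says that at time $n/t_a$ the ratio of consecutive values of $Q_a$ is multiplied by $1-\prod_bQ_b^{-C_{ba}}$. Thus the classical map $\si$ is the induced evolution of $z^{\ga_a}=\prod_b Q_{b,0}^{C_{ba}}$ and $x^{\al_a}=\prod_b(Q_{b,1}/Q_{b,0})^{C'_{ba}}$. Outside finite type we study this form of the system, as in \cite{Wil}.

For $t=1$ put $X_a=-Y_{a,1}^{-1}$ and $X_a'=-Y_{a,0}$. At $v=1$ we get $\si(X'_a)=X_a^{-1}$ and $\si(X_a)=X_a'X_a^2\prod_b(1+X_b^{-1})^{C_{ba}}$, which is the factorization mapping of \cite{Wil}. These functions map the leaves of $\CX$ finitely onto the symplectic leaves preserved by that mapping.
\end{remark}

\section{Rank One}\label{sec:rankone}

In this section we fix a node $a$ and conjugate its dynamics to the free motion. In the new coordinates the contribution of the remaining nodes is $s_a$-invariant. We then describe the Laurent polynomials which have this symmetry.

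For computations we adjoin $\xi=x^{\al_a/2}$ and $\zeta=z^{\ga_a/2}$. Put $p=q_a^{1/4}$ and $\ka=p^2$, so that $\zeta\xi=\ka\xi\zeta$. The enlarged quantum torus is the tensor product of the one generated by $\xi,\zeta$ with the span of the \emph{orthogonal} monomials, those with $\al_a^\vee(\mu)=\ga_a^\vee(\be)=0$. For $n\in\BZ$ let
\[
e_n=p^n\xi^n\zeta,\qquad U_n=\frac{p}{1-\xi^{-2}}\,e_n+\frac{p}{1-\xi^{2}}\,e_n^{-1}=\frac{p}{1-x^{-\al_a}}\,(1-x^{-\al_a}Y_{a,n})\,e_n .
\]
The $U_n$ are $s_a$-invariant. Up to normalization they are the type $A_1$ difference operators of \cite{DK24}.

\begin{lemma}\label{lem:U}
For all $n$,
\[
U_nU_{n+1}=\ka U_{n+1}U_n,\quad \ka U_{n+1}U_{n-1}=U_n^2-\ka,\quad (\xi+\xi^{-1})U_n=p^{-1}U_{n+1}+pU_{n-1}.
\]
\end{lemma}

\begin{proof}
The third identity is immediate. With $c_k=\ka^k\xi-\ka^{-k}\xi^{-1}$ we have
\[
p^{-n-3m}U_{n-1}U_{m-1}=\frac1{c_0}\Big(\frac{\xi^{n+m}}{c_1}\zeta^2+\frac{\xi^{-n-m}}{c_{-1}}\zeta^{-2}-J_{n,m}\Big),\quad J_{n,m}=\ka^{-2m}\Big(\frac{\xi^{n-m}}{c_1}+\frac{\xi^{m-n}}{c_{-1}}\Big).
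\]
Since $J_{0,1}=J_{1,0}$ and $J_{1,-1}-J_{0,0}=\ka c_0$, the first two identities hold for $n=-1$. The automorphism fixing $\xi$ and taking $e_n$ to $e_{n+1}$ gives them for all $n$.
\end{proof}

As $e_0e_1=\ka e_1e_0$, there is a homomorphism $\Phi_a$ from the enlarged quantum torus to the enlarged $\hD$ which fixes orthogonal monomials and takes $e_0,e_1$ to $U_0,U_1$. It multiplies each monomial by a power series in $z^{-\ga_a}$ with coefficients rational in $x^{\al_a}$, so it takes $\CT$ into $\hD$. More precisely,
\begin{equation}\label{eq:lead}
\Phi_a(fz^\be)=\Theta_a(fz^\be)+(\text{terms supported in }\be-\BZ_{>0}\ga_a),
\end{equation}
where $\Theta_a$ is the automorphism fixing $\xi$ and the orthogonal monomials and taking $\zeta$ to $p(1-x^{-\al_a})^{-1}\zeta$. In particular nonzero elements of $R[P]$ have invertible images. Hence $\Phi_a$ extends to an automorphism of $\hD$, which satisfies \eqref{eq:lead} for all $f\in F$.

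\begin{defn}
\textbf{(Symmetric Series)} Let $\CB_a$ be the ring of $u\in\hD$ for which $\Phi_a(u)$ is $s_a$-invariant. Let $\CB=\bigcap_a\CB_a$ and $\CU=\CT\cap\CB$.
\end{defn}

Put $\hat e_n=\Phi_a^{-1}(U_n)$ and $h=\Phi_a^{-1}(\xi+\xi^{-1})$. Lemma \ref{lem:U} gives $\hat e_{-1}=e_{-1}-e_1^{-1}$ and $\hat e_2=e_2-e_0^{-1}$, and then
\begin{equation}\label{eq:h}
h=\xi+\xi^{-1}(1-\ka Y_{a,0}),\qquad h\hat e_n=p^{-1}\hat e_{n+1}+p\hat e_{n-1}.
\end{equation}
Thus every $\hat e_n$ is a polynomial over $R$ in $e_0$, $e_1$, and $h$.

\begin{lemma}\label{lem:perturb}
Let $g_a=E_a(Y_{a,1})\cdots E_a(Y_{a,t_a})$ and $\si_a=\Ad(g_a)\circ\phi$. Then $\Phi_a\si_a=\phi\Phi_a$ and $gg_a^{-1}\in\CB_a$.
\end{lemma}

\begin{proof}
Let $K_m=\Ad(E_a(Y_{a,1})\cdots E_a(Y_{a,m}))$. It fixes orthogonal monomials, and we claim it takes $e_m,e_{m+1}$ to $\hat e_m,\hat e_{m+1}$. Indeed $Y_{a,m}=e_m^{-2}$, so $\Ad(E_a(Y_{a,m}))$ fixes $e_m$ and takes $e_{m+1}$ to
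\[
(1-\ka e_m^{-2})e_{m+1}=(\ka^{-1}e_m^2-1)e_{m-1}^{-1}.
\]
The claim follows by induction from Lemma \ref{lem:U}. For $m=t_a$ it gives $\Phi_a\si_a(e_n)=U_{n+t_a}=\phi(U_n)$ for $n=0,1$, which proves the first assertion.

Moving the factors $E_a$ of $g$ to the right shows that $gg_a^{-1}$ is a product of series $E_b(K_m(Y_{b,n}))$, with $b\ne a$ and $m=\lfloor nt_a/t_b\rfloor$. Up to a scalar and an orthogonal monomial, $Y_{b,n}$ is $\xi^k\zeta^j$ with $j=-C_{ab}\ge0$ and $k=jnt_a/t_b\in\BZ$. Since $mj\le k\le(m+1)j$, this is proportional to a product of \emph{nonnegative} powers of $e_m$ and $e_{m+1}$. Hence $\Phi_aK_m(Y_{b,n})$ is an orthogonal monomial times a polynomial in $U_m$ and $U_{m+1}$, and is $s_a$-invariant.
\end{proof}

Fix a rational number $\tau$ with $0<\tau t_b<1$ for all $b\in I$. The \emph{weight} of a monomial is
\[
\wt e(\mu,\be)=\mu-\tau\bar\be .
\]
The next lemma uses the quantum form of the Sherman--Zelevinsky basis of the Kronecker cluster algebra \cite{SZ}.

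\begin{lemma}\label{lem:basic}
Suppose that $\ga_a^\vee(\be)>0$, or that $\ga_a^\vee(\be)=0\le\al_a^\vee(\mu)$. Then $\CT\cap\CB_a$ contains an element which is the sum of a head and a tail as follows.
\begin{enumerate}
\item The head is $e(\mu,\be)$ in the first case, and the sum of its $s_a$-orbit in the second.
\item The tail is supported in $\be-\BZ_{>0}\ga_a$, and the weights of its monomials lie strictly between $\wt e(\mu,\be)$ and $s_a\wt e(\mu,\be)$.
\end{enumerate}
\end{lemma}

We call the elements constructed in the proof $a$-\emph{basic}.

\begin{proof}
Call $|\al_a^\vee(\wt e)|$ the size of a monomial $e$. Size is subadditive, and $e_n$ has size $|n-\tau t_a|$. The last monomial of $h$ in \eqref{eq:h} has size $|2\tau t_a-1|<1$. Induction on the recurrence \eqref{eq:h}, in both directions from $n=0,1$, shows that $\hat e_n$ is $e_n$ plus monomials of smaller size and lower degree in $\zeta$.

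Let $j=\ga_a^\vee(\be)$ and $k=\al_a^\vee(\mu)$. If $j>0$, write $k=nj+i$ with $0\le i<j$. Up to a power of $v$, $e(\mu,\be)$ is an orthogonal monomial times $e_n^{j-i}e_{n+1}^i$. Replace this factor by $\hat e_n^{j-i}\hat e_{n+1}^i$. If $n=0$ nothing changes. Otherwise $n-\tau t_a$ and $n+1-\tau t_a$ have the same sign, so the sizes of the leading monomials add, and all new monomials have smaller size.

If $j=k=0$ we take the head itself. If $j=0<k$, the head is an orthogonal monomial times $\xi^k+\xi^{-k}$. This is a polynomial of degree $k$ in $\xi+\xi^{-1}$, and we replace its argument by $h$. The new monomials have size less than $k$.

In all cases the weights that occur are congruent modulo $\BQ\al_a$, which gives (2).
\end{proof}

Given a $W$-stable convex set $\Pi\subset V$, we call a term $fz^\be$ \emph{good} if it is an $R$-combination of monomials with weights in $\Pi$. An $a$-\emph{string} is a coset of $\BZ\ga_a$ in $\Lambda$.

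\begin{lemma}\label{lem:string}
Let $u\in\CB_a$ and $\be\in\Lambda$, and suppose the terms of $u$ at $\be+k\ga_a$ are good for all $k>0$.
\begin{enumerate}
\item If $\ga_a^\vee(\be)<0$, the part of $u$ on the $a$-string of $\be$ is a finite $R$-combination of $a$-basic elements with weights in $\Pi$. In particular $u_\be z^\be$ is good.
\item If $\ga_a^\vee(\be)=0$, then $(u_\be-s_au_\be)z^\be$ is good.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:lead} we may assume $u$ is supported on this string. The same formula shows that the highest term $fz^{\be'}$ of an element of $\CB_a$ on a string satisfies
\begin{equation}\label{eq:top}
\ga_a^\vee(\be')\ge0,\qquad\text{and }s_af=f\text{ if }\ga_a^\vee(\be')=0 .
\end{equation}
If this term is good, it is therefore a combination of heads of basic elements, whose tails are good by convexity. Subtracting these and repeating, we reach an element $u'\in\CB_a$ supported in $\be-\BZ_{\ge0}\ga_a$. By \eqref{eq:top}, $u'=0$ in case (1), and $u'_\be$ is $s_a$-invariant in case (2).
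\end{proof}

\section{Conserved Quantities}

Throughout this section $C$ is of finite or affine type. A formal normal form for $\si$ provides many conserved series. We show that the symmetric ones lie in $\CB$, and then use the rank one results to find Laurent polynomials among them.

\begin{lemma}\label{lem:normal}
For $y\in1+\fm$ there are unique $S,Z\in1+\fm$ such that $y\phi(S)=SZ$, $Z\in\CN$, and the null part of $S$ is $1$. If $y$ is $s_a$-invariant, so are $S$ and $S^{-1}$.
\end{lemma}

\begin{proof}
The coefficient of $z^\be$ in the equation expresses $(\chi_\be-1)S_\be-Z_\be$ in terms of $y$ and higher coefficients of $S$ and $Z$. This determines $S_\be$ if $\be$ is not null and $Z_\be$ if it is. The supports of $S$ and $Z$ lie in the monoid generated by that of $y$. If $y$ is $s_a$-invariant, they therefore lie in $-(\Gamma_+\cap s_a\Gamma_+)$. On series with this support $s_a$ acts as an automorphism commuting with $\phi$, so invariance follows from uniqueness.
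\end{proof}

From now on $S$ and $Z$ denote the solution for $y=g$.

In finite type, each positive root $\al=w\al_a$ has a partner $\ga=w\ga_a$, a parameter $q_\al=q_a$, and an automorphism $\Theta_\al=w\Theta_aw^{-1}$, all depending only on $\al$. The $\Theta_\al$ fix $F$ and rescale each $z^\be$, so they commute with one another and with $\phi$. Let $\Theta$ be their product. For dominant $\be$,
\begin{equation}\label{eq:Delta}
\Theta(z^\be)\in v^{\BZ}\Delta_\be^{-1}z^\be,\qquad \Delta_\be=\prod_{\al>0}\ \prod_{k=0}^{\ga^\vee(\be)-1}(1-q_\al^{-k}x^{-\al}).
\end{equation}
Note that $\Delta_\be$ is $W_\be$-invariant.

\begin{prop}\label{prop:weyl}
\leavevmode
\begin{enumerate}
\item The conserved elements of $\hD$ form the commutative ring $S\CN S^{-1}$.
\item If $f\in\CN$ is $W$-invariant, then $SfS^{-1}\in\CB$.
\item In finite type, $\Phi=\Theta\circ\Ad(S^{-1})$ satisfies $\Phi\si=\phi\Phi$ and $\Phi(\CB)=\cD^W$.
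\end{enumerate}
\end{prop}

\begin{proof}
We have $\Ad(S^{-1})\si\Ad(S)=\Ad(Z)\phi$. This automorphism fixes $\CN$ and preserves the decomposition of series according to $\bar\be$. It multiplies the highest term of each component by $\chi_\be$, so it fixes nothing else. This proves (1).

Apply Lemma \ref{lem:normal} to $g_a$. We get $S_a$, supported in $-\BZ_{\ge0}\ga_a$, with $g_a\phi(S_a)=S_a$. By Lemma \ref{lem:perturb}, $\Phi_a\Ad(S_a)$ commutes with $\phi$. It preserves $a$-strings and has the same leading terms as $\Theta_a$. The $\chi_\be$ along a string are distinct, so it creates no lower terms, first when applied to $f\in F$ and then when applied to $z^\be$. Thus $\Phi_a\Ad(S_a)=\Theta_a$. Setting $S'=\Phi_a(SS_a^{-1})$, we obtain
\begin{equation}\label{eq:compare}
\Phi_a(SuS^{-1})=S'\,\Theta_a(u)\,S'^{-1}\qquad(u\in\hD).
\end{equation}
The series $g'=\Phi_a(gg_a^{-1})$ is $s_a$-invariant by Lemma \ref{lem:perturb}. As $\Theta_a$ fixes $\CN$,
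\[
g'\phi(S')=\Phi_a\big(gg_a^{-1}\si_a(SS_a^{-1})\big)=\Phi_a\big(g\phi(S)S_a^{-1}\big)=\Phi_a(SZS_a^{-1})=S'Z .
\]
This equation persists when $S'$ is divided on the right by its null part. By Lemma \ref{lem:normal}, $S'$ is then an $s_a$-invariant unit times a unit of $\CN$. Now (2) follows from \eqref{eq:compare}.

In finite type $Z=1$, so $\Phi\si=\phi\Phi$, and $S'$ itself is $s_a$-invariant. Also $\Theta\Theta_a^{-1}$ commutes with $s_a$, since $s_a$ permutes the positive roots other than $\al_a$. By \eqref{eq:compare}, $u\in\CB_a$ if and only if $\Phi(u)$ is $s_a$-invariant. A $W$-stable support which is bounded above is finite, and (3) follows.
\end{proof}

Call the monomial $e(\mu,\be)$ \emph{dominant} if $\be$ is dominant and $\al_a^\vee(\mu)\ge0$ for all $a\in I_0$ with $\ga_a^\vee(\be)=0$. For dominant $\be$, each $W_\be$-orbit of monomials $e(\nu,\be)$ contains exactly one dominant monomial.

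\begin{thm}\label{thm:basis}
For each dominant monomial $e(\mu,\be)$ there is a unique $\vt_{\mu,\be}\in\CU$ in which it has coefficient $1$ and no other dominant monomial occurs. These elements form an $R$-basis of $\CU$ and have the following properties.
\begin{enumerate}
\item $\vt_{\mu,\be}$ is the sum of the $W_\be$-orbit of $e(\mu,\be)$ and of terms supported below $\be$.
\item Its weights lie in the convex hull $\Pi$ of $W\!\wt e(\mu,\be)$, and only the monomials of that orbit have weights at vertices of $\Pi$.
\item If $\be$ is null, $\vt_{\mu,\be}$ is conserved.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eq:top}, a maximal element $\be'$ of the support of a nonzero element of $\CU$ is dominant and has a $W_{\be'}$-invariant coefficient. So every nonzero element of $\CU$ contains a dominant monomial. Uniqueness and the basis property thus follow from existence.

For dominant $\be'$ and $f\in F^{W_{\be'}}$, Proposition \ref{prop:weyl} provides an element of $\CB$ equal to $fz^{\be'}$ plus lower terms. If $\be'$ is null we take the conserved series $Sfz^{\be'}S^{-1}$. Otherwise $C$ is of finite type, and we apply $\Phi^{-1}$ to the sum of the $W$-orbit of $\Theta(fz^{\be'})$. We call this element the lift of $fz^{\be'}$.

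Let $u$ be the lift of the orbit sum in (1). We go through the $\be'<\be$ in order of increasing height of $\be-\be'$ in $\Gamma_+$, arranging that the term of $u$ at $\be'$ is good and has no dominant monomial. If $\be'$ is not dominant, this already holds by Lemma \ref{lem:string}(1). If $\be'$ is dominant, Lemma \ref{lem:string}(2) shows that $(u_{\be'}-wu_{\be'})z^{\be'}$ is good for the simple reflections $w\in W_{\be'}$. Good terms at $\be'$ are stable under $W_{\be'}$, so the same is true for all $w\in W_{\be'}$. This group acts on $F$ through a finite group, and averaging shows that $u_{\be'}z^{\be'}$ is a good term plus an invariant one. By moving orbit sums into the invariant part, we may assume the good part has no dominant monomial. We then subtract from $u$ the lift of the invariant part.

The process converges to a series $u\in\CB$ all of whose terms are good. It satisfies (1) and (3), and its only dominant monomial is $e(\mu,\be)$. It remains to prove that $u$ is a finite sum and satisfies the second half of (2).

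For each $a$, Lemma \ref{lem:string}(1) expands $u$ string by string in $a$-basic elements with weights in $\Pi$. Let $u^\varrho$ be the part of $u$ whose weights have Euclidean norm $\varrho$. The weights lie in a lattice, so finitely many $\varrho$ are possible. We show by descending induction that $u^\varrho$ is finite and that each expansion has finitely many heads of norm $\varrho$.

Tails have strictly smaller norm than their heads. By induction, for each $a$ the series $u^\varrho$ therefore differs by finitely many monomials from the combination of the heads of norm $\varrho$. So for all but finitely many $\be'$, its coefficient at $\be'$ vanishes unless $\be'$ is dominant, and is then $W_{\be'}$-invariant. A nonzero coefficient of this kind contains a dominant monomial. Hence $u^\varrho$ is finite. Distinct $a$-basic elements have disjoint heads, so finitely many heads of norm $\varrho$ occur.

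For the largest $\varrho$ there are no exceptional $\be'$, so $u^\varrho$ is exactly the orbit sum in (1).
\end{proof}

\begin{thm}\label{thm:integrable}
Let $C$ be of finite or affine type, and let $H_a=\vt_{\omega_a,0}\in\CT$ for $a\in I_0$. These $r$ elements are conserved and commute. Their monomials form a basis, over the center $R[\Gamma_0]$ of $\CT$, of the span of the $\vt_{\mu,\be}$ with $\be$ null. At $v=1$ they are conserved, Poisson commute, and are algebraically independent on every symplectic leaf of $\CX$.
\end{thm}

\begin{proof}
They are conserved by Theorem \ref{thm:basis} and commute by Proposition \ref{prop:weyl}(1). Setting $v=1$ gives conservation and Poisson commutativity on $\CX$.

By Theorem \ref{thm:basis}(2), $x^{\omega_a}$ is the unique monomial of $H_a$ whose weight has maximal height. So for $\lambda=\sum n_a\omega_a$, the same is true of $x^\lambda$ in $\prod H_a^{n_a}$. This product lies in $\CU$ and is supported in $-\Gamma_+$, whose dominant elements are null. It is therefore $\vt_{\lambda,0}$ plus a combination of elements $\vt_{\mu,\be}=z^\be\vt_{\mu,0}$ with $\be$ null and $\hgt\mu<\hgt\lambda$. This gives the basis statement.

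The $z^\be$ with $\be$ null have weight zero, so the grading by weight descends to each leaf. There the products $\prod H_a^{n_a}$ still have distinct leading terms $x^\lambda$, and are linearly independent.
\end{proof}

\begin{example}
In type $G_2^{(1)}$ we have $t=(1,3)$. Set $v=1$ and rescale the variables so that the sign in \eqref{eq:Q} becomes a plus. Put $x_a=Q_{a,1}/Q_{a,0}$, $y_1=Q_{2,0}/Q_{1,0}^2$, and $y_2=Q_{1,0}^3/Q_{2,0}^2$. Completing the orbit of $x_2$ to a sum of basic elements for both nodes gives
\[
H_2=x_2+\Big(\frac{x_1}{x_2}+\frac1{x_2}\Big)(1+y_2)+\Big(\frac{x_2^2}{x_1}+\frac{x_2}{x_1}\Big)(1+y_1)+\frac{x_1}{x_2^2}(1+y_2)^2+2y_2+y_1y_2 .
\]
For instance, one unit of time takes $(Q_{1,0},Q_{1,1},Q_{2,0},Q_{2,1})=(1,1,1,1)$ to $(1,6,5,13)$, and $H_2=16$ at both points.
\end{example}

\section{Rational First Integrals}

We now show that Weyl group symmetry is also necessary: the leading term of any classical first integral is $W$-invariant. This rules out first integrals in indefinite type, and shows that the previous section found all conserved Laurent polynomials in the other types.

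\begin{thm}\label{thm:all}
\leavevmode
\begin{enumerate}
\item If $C$ is of indefinite type, every $\si$-invariant rational function on a symplectic leaf of $\CX$ is constant.
\item If $C$ is of finite or affine type, the conserved elements of $\CT$ form the polynomial ring over $R[\Gamma_0]$ in the $H_a$.
\item If $C$ is of finite type, the $H_a$ generate the field of $\si$-invariant rational functions on $\CX$.
\end{enumerate}
\end{thm}

Let $\CY$ be the given leaf in indefinite type, and let $\CY=\CX$ otherwise. Call a real linear functional $\ell$ on $\Lambda$ \emph{positive} if all $\ell(\ga_a)>0$ and, in indefinite type, $\ell(\Gamma_0)=0$. Positive functionals exist; in indefinite type \cite[Theorem 4.3]{Kac} gives $n_b>0$ with $\sum_bn_bC_{ba}<0$ for all $a$, and we take $-\sum n_b\ga_b^\vee$. The initial form $\ini_\ell$ of a Laurent polynomial on $\CY$ is the sum of its terms with $\ell(\be)$ maximal. It extends multiplicatively to rational functions.

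\begin{proof}
We use Lemma \ref{lem:initial} below. For (1), we first check that $\BC(P)^W=\BC$. The representation $V$ is irreducible, because a nonzero stable subspace contains some $\al_a$ and hence all of them. So if one nonzero vector had a finite orbit, $W$ would act through a finite group. It would then preserve a positive definite form. This form would be proportional to the given one since the diagram is connected, which is impossible in indefinite type. Now write $f\in\BC(P)^W$ in lowest terms. Its numerator and denominator are $W$-invariant up to units, so the differences of their exponents have finite orbits. Thus $f$ is a monomial, and so is constant.

By the lemma, every nonzero invariant $u$ has a constant initial form $c$. The invariant $u-c$ has lower $\ell$-degree, so it is zero. The same subtraction proves (3), since the initial forms of the $H_a$ are the orbit sums of the $x^{\omega_a}$, and these generate $\BC(P)^W$.

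For (2), let $u\in\CT$ be conserved. By Theorem \ref{thm:integrable} we may subtract a polynomial in the $H_a$ so that $u$ contains no dominant monomial with $\be$ null. If $u\ne0$, divide it by the largest possible power of $v-1$ and set $v=1$. By the lemma the result contains such a monomial, a contradiction.
\end{proof}

\begin{lemma}\label{lem:initial}
If $u\neq0$ is a $\si$-invariant rational function on $\CY$ and $\ell$ is positive, then $\ini_\ell u=fz^\be$ with $\be$ null and $f\in\BC(P)^W$.
\end{lemma}

\begin{proof}
Consider first a $\phi$-invariant rational function, written in lowest terms as a quotient of Laurent polynomials in $z$ over $\BC(P)$. Since $\phi$ preserves supports, it multiplies the numerator and denominator by the same element of $\BC(P)$. All their exponents therefore have the same image in $V$. If the function is homogeneous for some functional, nonzero on $\delta$ in affine type, it follows that it has the form $fz^\be$ with $\be$ null.

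By \eqref{eq:kick}, $\ini_\ell\circ\si=\phi\circ\ini_\ell$, so $\ini_\ell u$ has this form. It is then unchanged by small changes of $\ell$. As positive functionals form a convex set, it is independent of $\ell$.

The functional $\ell_a=\ell-\frac12\ell(\ga_a)\ga_a^\vee$ vanishes on $\ga_a$, is positive on the other simple roots, and agrees with $\ell$ on $\Gamma_0$. By \eqref{eq:kick}, $u'=\ini_{\ell_a}u$ is $\si_a$-invariant. For small $\varepsilon>0$ we have $\ini_\ell u'=\ini_{\ell_a+\varepsilon\ell}u=fz^\be$.

At $v=1$ the formulas defining $\Phi_a$ give an embedding of the function field of $\CY$ into its $s_a$-invariant subfield. This embedding preserves $\ell_a$-homogeneity and satisfies $\Phi_a\si_a=\phi\Phi_a$. By the first paragraph, $\Phi_a(u')$ is a single term with null exponent. It thus equals its initial form, which is $\Theta_a(fz^\be)=fz^\be$ by \eqref{eq:lead}. Hence $s_af=f$.
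\end{proof}

\section{The Affine Grassmannian}

In this section $C$ is of finite type. We have embedded $\CU$ into the ring of $W$-invariant difference operators, and we now determine the image. In untwisted types it is the ring obtained from the affine Grassmannian by localization at fixed points.

Let $A=\BC(v)[P]^W$. Let $F_R\subset F$ be the ring of fractions of elements of $R[P]$ whose denominator is not divisible by any $v-v_0$, $v_0\in\BC^*$. By Gauss's lemma $F_R\cap\BC(v)[P]=R[P]$. We let $\cD$ act on $F$ in the standard way, with $z^\be(f)=z^\be fz^{-\be}$.

\begin{defn}\label{def:P}
\textbf{(Regular Operators)} Let $\CP\subset\cD$ be the $R$-span of the operators $D$ such that
\begin{enumerate}
\item $D$ is supported in a single coset of $\Gamma$,
\item $D(A)\subset A$,
\item the coefficients of $D$ lie in $F_R$.
\end{enumerate}
\end{defn}

In untwisted type $\fg^{(1)}$, normalize the form so that $q_a=q$. Then the $\al_a$ are the simple roots of $\fg$, $P$ is its weight lattice, and $\Lambda$ is its coweight lattice. Let $\CK=\BC\otimes K^{\widetilde G(\CO)\rtimes\BC^*}(\Gr_G)$, where $\CO$ is the ring of formal power series and $\BC^*$ acts by the $N$-fold cover of loop rotation. We use two standard consequences of equivariant localization; see \cite{BFM}, \cite[Remark 3.9, Sections 5--6]{BFN}, and \cite[Section 8]{FT}.
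\begin{enumerate}
\item[(K1)] Expansion in the classes of the torus fixed points, which are indexed by $\Lambda$, is a ring embedding $\CK\hookrightarrow\cD$. Its denominators are products of factors $1-q^kx^\al$. The image of a class acts on a character of $\widetilde G$ by tensoring with the associated vector bundle and taking the Euler characteristic.
\item[(K2)] For dominant $\be$, the equivariant $K$-group of the orbit $\Gr^\be$ is $R[P]^{W_\be}$. Each class $f$ extends to the orbit closure, and an extension maps to $\Delta_\be^{-1}fz^\be$ plus lower terms.
\end{enumerate}

\begin{thm}\label{thm:grass}
Let $C$ be of finite type.
\begin{enumerate}
\item After rescaling the $Q_{a,0}$, $Q_{a,1}$ by roots of unity, $\CU$ is the quantum upper cluster algebra with this initial cluster and exchange matrix
\[
B=\begin{pmatrix}C'-C&C\\-C'&0\end{pmatrix}.
\]
\item There is an automorphism $\Psi$ of $\hD$ with $\Psi\si=\phi\Psi$ which restricts to an $R$-algebra isomorphism $\CU\cong\CP$. It takes $\vt_{\lambda,0}$ to the orbit sum of $x^\lambda$.
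\item In untwisted type $\CP=\CK$.
\end{enumerate}
\end{thm}

Up to sign and transposition, $B$ is the matrix of \cite{DK09} in untwisted types and that of \cite{Wil} when $t=1$.

\begin{proof}
Part (1) is Lemma \ref{lem:upper}. The components of $\Gr_G$ are indexed by $\Lambda/\Gamma$, so (K1) gives $\CK\subset\CP$. Then (3) follows from (K2) and Lemma \ref{lem:poles}(2).

For (2), we first construct a $\CU$-module. Let $\CT$ act on $\BC(v)[P]$ with $x^\mu$ acting by multiplication and $z^\be\cdot x^\nu=q^{(\be,\nu+\rho/2)}x^\nu$, where $\rho=\sum\omega_a$. In the notation of Section \ref{sec:rankone}, $1-\ka Y_{a,0}$ kills $x^\nu$ when $\al_a^\vee(\nu)=0$. By \eqref{eq:h}, the span of the $x^\nu$ with $\al_a^\vee(\nu)\ge0$ is preserved by $h$, as well as by $e_0$, $e_1$, and the orthogonal monomials. It is thus preserved by all $a$-basic elements. Hence $\CU$ preserves the span $M$ of the $x^\nu$ with $\nu$ dominant.

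Regard $M$ as a module over $\CE=\BC(v)\Phi(\CU)\subset\cD^W$. By construction $\Phi(\vt_{\lambda,0})$ is the orbit sum of $x^\lambda$, so $A\subset\CE$. By Theorem \ref{thm:basis}, $\vt_{\lambda,0}\cdot1$ is $x^\lambda$ plus monomials of smaller height. So $M$ is freely generated by $1$ over $A$.

The leading terms in Theorem \ref{thm:basis}(1) show that $F^W\otimes_A\CE=\cD^W$. By Galois descent $F\otimes_A\CE=\cD$. Therefore the $\cD$-module
\[
\cD\otimes_\CE M=F\otimes_AM=F
\]
is one-dimensional over $F$. The action of $W$ on the first factor is well defined and corresponds to its usual action on $F$. Let $\eta_\be\in F^*$ be the image of $z^\be\otimes1$. Then
\begin{equation}\label{eq:eta}
\eta_{\be+\be'}=\eta_\be\,z^\be(\eta_{\be'}),\qquad \eta_{w\be}=w(\eta_\be).
\end{equation}
So $\Xi(fz^\be)=f\eta_\be z^\be$ defines an automorphism commuting with $W$ and $\phi$. An operator $D$ acts on this module as $\Xi(D)$ does on $F$ in the standard action. Put $\Psi=\Xi\Phi$. As $\CE$ preserves $1\otimes M=A$, each $\Psi(\vt_{\mu,\be})$ satisfies conditions (1) and (2) of Definition \ref{def:P}.

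Next we show that each $\eta_\be$ is a unit of $R[P]$. For dominant $\be$, the support of $\Psi(\vt_{0,\be})$ is $W$-stable and bounded above by $\be$, so $\be$ has maximal norm in it. By \eqref{eq:Delta} and Lemma \ref{lem:poles}(1), $\eta_\be\in\BC(v)[P]$. By \eqref{eq:eta} this holds for all $\be$, and $\eta_\be$ is a unit of $\BC(v)[P]$. Its order of vanishing along $v=v_0\ne0$ is an additive, $W$-invariant function of $\be$, and so is zero.

For condition (3), consider the series with coefficients in $F_R$. They are preserved by $\si$, $\Theta$, and $\Xi$, and we claim they are preserved by $\Ad(S)$. If $u=SfS^{-1}$ with $f\in F_R$, then $\si(u)=u$. If $u=Sz^\be S^{-1}$, then $\si(u)=(S\chi_\be S^{-1})u$. Treat these cases in turn, taking $\be=0$ in the first. Comparing coefficients shows by descending induction on $\be'<\be$ that $(\chi_{\be'}-\chi_\be)u_{\be'}\in F_R$. Since $\chi_{\be'}-\chi_\be$ is a unit of $F_R$, the claim follows. As $\Ad(S)$ is unitriangular, its inverse preserves these series too.

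Thus $\Psi(\CU)\subset\CP$. Equality follows from Theorem \ref{thm:basis}(1), \eqref{eq:Delta}, and Lemma \ref{lem:poles}(2).
\end{proof}

\begin{remark}
If $u\in\CU$ and $\Psi(u)=\sum D_\be z^\be$, then $\Psi(\si^ku)=\sum\chi_\be^kD_\be z^\be$. So the evolution of every element of the upper cluster algebra is a finite sum of exponentials in the time $k$.
\end{remark}

\begin{lemma}\label{lem:upper}
Part (1) of Theorem \ref{thm:grass} holds.
\end{lemma}

\begin{proof}
The columns of $B$ are the exponents of $Y_{a,1}$ and $Y_{a,0}^{-1}$ in the variables $Q_{b,0},Q_{b,1}$. These monomials commute with all the variables except $Q_{a,0}$ and $Q_{a,1}$ respectively, with which they $q_a$-commute. So we have a quantum seed. Rescaling $z^\be$ by a character of $\Lambda$ with value $-1$ on each $\ga_a$ accounts for the signs in the exchange relations.

We use two results of \cite[Sections 5 and 7]{BZ}. A quantum upper cluster algebra is the intersection of the initial quantum torus with those of the adjacent seeds. For an acyclic seed it is generated by the initial cluster variables and their one-step mutations.

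Fix $a$ and adjoin $\xi,\zeta$. Up to monomials in the unmutated variables, the mutations of $Q_{a,0}$ and $Q_{a,1}$ are $\hat e_2=e_2-e_0^{-1}$ and $\hat e_{-1}=e_{-1}-e_1^{-1}$. So the initial torus and these two adjacent tori are generated over the orthogonal monomials by $\hat e_n^{\pm1},\hat e_{n+1}^{\pm1}$ for $n=0,1,-1$. By the cited results for the Kronecker seed, their intersection is generated over the orthogonal monomials by $\hat e_{-1},\dots,\hat e_2$. Its image under $\Phi_a$ is therefore $s_a$-invariant. On the other hand it contains $h$, by Lemma \ref{lem:U}, and so contains all $a$-basic elements.

All these rings are graded by the enlarged exponent lattice modulo $P\oplus\Lambda$. Taking degree zero and using Lemma \ref{lem:string}, the intersection of the three original tori is $\CT\cap\CB_a$. Now intersect over $a$.
\end{proof}

The last lemma is in the spirit of the residue description of Hecke algebras in \cite{GKV}.

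\begin{lemma}\label{lem:poles}
\leavevmode
\begin{enumerate}
\item Let $D$ satisfy conditions (1) and (2) of Definition \ref{def:P}. Then $D$ is $W$-invariant. If $\be$ is dominant and of maximal norm in its support, then $\Delta_\be D_\be\in\BC(v)[P]^{W_\be}$.
\item Suppose an $R$-submodule of $\CP$ contains an operator equal to $\Delta_\be^{-1}fz^\be$ plus lower terms for every dominant $\be$ and every $f\in R[P]^{W_\be}$. Then it is all of $\CP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=\Spec\BC(v)[P]$, and write $z^\be(f)(x)=f(q^\be x)$. At the generic point $x$ of $T$, the points $q^\be x$ lie in distinct $W$-orbits. So the homomorphisms $z^\be\colon A\to F$ are distinct, and hence linearly independent over $F$. Since $w(D)-D$ kills $A$, it is zero.

Now let $x$ be the generic point of a prime divisor $\fp$ of $T$. Call $\be'\ne\be$ in the support of $D$ a \emph{neighbor} of $\be$ if $q^{\be'}x=w(q^\be x)$ for some $w\in W$. In that case $w\ne1$ and all characters $x^{w\mu-\mu}$ are constant on $\fp$. So $w$ is the reflection in a positive root $\al$, which is determined by $\fp$. The condition then reads
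\[
(x^\al)^{\al^\vee(\mu)}=q^{(s_\al\be-\be',\,\mu)}\quad\text{on $\fp$, for all }\mu\in P.
\]
As $\be-\be'\in\Gamma$, this forces $\be'=\be-m\ga$ with $m\in\BZ$, and $x^\al=q_\al^{m-j}$ on $\fp$, where $j=\ga^\vee(\be)$. So there is at most one neighbor. If there is one, $|\be'|\le|\be|$ gives $0<m\le j$, and therefore $\Delta_\be$ vanishes on $\fp$.

For each $\be'\ne\be$ in the support, choose $f_{\be'}\in A$ so that $z^\be(f_{\be'})-z^{\be'}(f_{\be'})$ has the least possible order along $\fp$. This order is $0$ if $\be'$ is not a neighbor. We claim it is $1$ for a neighbor. Indeed $(q^\be x)^\al=q_\al^m\ne1$, so $q^\be x$ has trivial stabilizer and $T\to T/W$ is \'etale there. The maps $q^\be$ and $s_\al q^{\be'}$ agree modulo $\fp$ but not modulo $\fp^2$, since $x^\al-q_\al^{m-j}$ is squarefree. Their compositions with $T\to T/W$ therefore also differ modulo $\fp^2$.

The operation $D\mapsto Df_{\be'}-z^{\be'}(f_{\be'})D$ removes the term at $\be'$, and preserves the property of mapping $A$ into $\BC(v)[P]$. Apply it for all $\be'\neq\be$ and evaluate on $1$. We find that
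\[
D_\be\prod_{\be'\neq\be}\big(z^\be(f_{\be'})-z^{\be'}(f_{\be'})\big)\in\BC(v)[P].
\]
Thus $\Delta_\be D_\be$ is regular along every $\fp$, which proves (1).

If $D$ also has coefficients in $F_R$, then $\Delta_\be D_\be\in R[P]^{W_\be}$. Subtracting one of the given operators removes the orbit $W\be$ from the support, and changes otherwise only terms of smaller norm. Part (2) follows by induction.
\end{proof}

\begin{example}
For $G=PGL_2$ we have $\Phi=\Phi_1$, and
\[
\Phi(Q_{1,n})=U_n=p^{n+1}\Big(\frac{\xi^n}{1-\xi^{-2}}\,\zeta+\frac{\xi^{-n}}{1-\xi^{2}}\,\zeta^{-1}\Big).
\]
Up to a power of $v$, this is the fixed point expansion of the line bundle of degree $n$ on the minuscule orbit $\mathbb P^1\subset\Gr_G$. The conserved quantity $H_1=h$ maps to $\xi+\xi^{-1}$, the character of the defining representation of $SL_2$. This recovers the rank one case found in \cite{BFM,CW}.
\end{example}

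\end{document}
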